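\documentclass[10pt,oneside]{article}
\usepackage{geometry,amsmath,amssymb,amsthm,esint}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\LIP}{LIP}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{Normals, half-spaces and differentiation into $L^1$\\ in metric measure spaces}
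\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract:}
We extend De Giorgi's blow-up analysis of sets of finite perimeter, and the
Cheeger--Kleiner differentiation theory for maps into $L^1$, to all complete doubling
spaces with a $1$-Poincar\'e inequality. Outside one null set, which depends only on the
space, every BV function has a normal vector in Cheeger's cotangent bundle, and its
asymptotic limits have constant normal. Every Lipschitz map into $L^1$ is metrically
differentiable almost everywhere, up to an explicit error that measures the failure of
hyperplanes to be connected. Finally, the asymptotic limits of generic sets of finite
perimeter are flat in measure if and only if all Lipschitz maps into $L^1$ are
differentiable in measure.}

\section{Introduction}

De Giorgi's blow-up theorem for a set of finite perimeter in $\R^n$ has two steps. First,
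the set has a normal vector at almost every boundary point, and each of its asymptotic
limits there has this vector as a constant normal. Second, a set with constant normal is
a half-space.

Let $X$ be a \emph{PI space}, by which we mean a complete metric space with a doubling
measure $\mu$ that supports a $1$-Poincar\'e inequality. Cheeger~\cite{Che} covered
almost all of $X$ by charts $(U,\ph)$, $\ph\colon X\to\R^k$, in which Lipschitz functions
are differentiable. Eriksson-Bique, Gill, Lahti and Shanmugalingam~\cite{EGLS} sought the
analog for sets of finite perimeter, and proved that their asymptotic limits are
quasiminimal sets. Quasiminimality singles out no direction: in $\R^n$ it holds for every
Lipschitz subgraph. Our first result is that the first step of De Giorgi's theorem holds
in every PI space, once a fixed null set is removed.

\begin{theorema}[Theorems~\ref{thm:normal} and~\ref{thm:blowup}]
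There is a set $N\subset X$ with $\mu(N)=0$ such that every set $E$ of locally finite
perimeter has a nonzero inner normal $\nu_E(x)\in\R^k$ at $P(E,\cdot)$-a.e.\
$x\notin N$. The normal is characterized by the Gauss--Green formula. Every asymptotic
limit $E_\infty\subset X_\infty$ of $E$ at such a point has constant normal:
\[
\int_{E_\infty}D_\infty\psi\,d\mu_\infty=-\nu_E(x)\int\psi\,d\pi
\]
for all compactly supported Lipschitz functions $\psi$. Here $D_\infty$ is the limit of
the rescaled Cheeger differentials, and $\pi$ is the limit of the rescaled perimeters.
\end{theorema}

The same holds, with the same $N$, for all BV functions, including their Cantor and jump
parts. The set $N$ cannot be omitted. Since it does not depend on $E$, it carries no
perimeter for almost every member of a \emph{test family}, that is, a family $(E_\omega)$
with $\int P(E_\omega,\cdot)\,dm(\omega)\le L\mu$.

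Test families are the level sets of Lipschitz maps into $L^1$. This is how Cheeger and
Kleiner~\cite{CK1} differentiated such maps on the Heisenberg group, and so proved that
it has no bi-Lipschitz embedding into $L^1$. For targets with the Radon--Nikod\'ym
property there is a differentiation theorem on all PI spaces~\cite{CK0}. For $L^1$ a
general theorem needs an error term, because Laakso's spaces do embed~\cite{CK3}. We
show that such a term is provided by the geometry of the \emph{hyperplanes}
$\{\ell\cdot\ph=\text{const}\}$. For a unit vector $\ell\in\R^k$, $0<\delta<1$ and
$y,z\in X$, put
\begin{equation}\label{eq:defect}
e^\ell_\delta(y,z):=\sup_A\inf_\gamma\Big[\Var(\ell\cdot\ph\circ\gamma)
+\delta\len\gamma+\int_\gamma\chi_A\,ds\Big]-|\ell\cdot(\ph(y)-\ph(z))|.
\end{equation}
Here $\gamma$ ranges over the rectifiable curves from $y$ to $z$, and $A$ over the Borel
sets with $\mu(A)\le\delta\mu(B(y,d(y,z)))$. For two points of one hyperplane,
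$e^\ell_\delta$ is small if they can be joined by nearly level curves, possibly long
ones, that almost avoid any given small obstacle.

\begin{theorema}[Theorem~\ref{thm:L1}]
Let $f\colon X\to L^1$ be Lipschitz. For $\mu$-a.e.\ $x$ there is a finite measure
$\sigma_x$ on $S^{k-1}$ such that, with $\|v\|_x:=\int|\ell\cdot v|\,d\sigma_x(\ell)$,
\[
-o(r)\le\|f(y)-f(z)\|_{L^1}-\|\ph(y)-\ph(z)\|_x
\le C\int e_\delta^\ell(y,z)\,d\sigma_x(\ell)+o(r)
\]
as $r\to0$, uniformly for $y,z\in B(x,r)$, for every fixed $\delta$.
\end{theorema}

So if hyperplanes are asymptotically connected, then every Lipschitz map into $L^1$ is
metrically differentiable, and $X$ embeds in $L^1$ only if it is rectifiable
(Corollary~\ref{cor:L1}). The proof needs no classification of sets. It splits the
\emph{target} into finitely many summands, on each of which the differential of $f$ almost
has rank one. We can therefore reverse the argument of~\cite{CK1}, and obtain the second
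step of De Giorgi's theorem from differentiation.

\begin{theorema}[Theorem~\ref{thm:flat}]
The following are equivalent, and both hold if hyperplanes are asymptotically connected.
\begin{itemize}
\item Every Lipschitz map $X\to L^1$ is metrically differentiable in measure.
\item For every test family, the relative measure in $B(x,r)$ of the symmetric difference
of $E_\omega$ and $\{y:\nu_{E_\omega}(x)\cdot(\ph(y)-\ph(x))>0\}$ tends to $0$ as
$r\to0$, locally in measure with respect to $dP(E_\omega,x)\,dm(\omega)$.
\end{itemize}
\end{theorema}

The BV theory used here is due to Miranda~\cite{Mir} and Ambrosio~\cite{A}. Blow-up
theorems with a normal were known in spaces with more structure. For Carnot groups they
are due to Franchi, Serapioni and Serra Cassano~\cite{FSS}, Ambrosio, Kleiner and
Le~Donne~\cite{AKL}, and Verzellesi~\cite{Ver}, who has just proved flatness almost
everywhere in every step. For RCD spaces see~\cite{ABS,BPS}. In general spaces,
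Gauss--Green formulas with abstract normal traces, in the spirit of
Anzellotti~\cite{Anz}, appear in~\cite{MMS,BCM,BG}. We use such traces, and show that
off $N$ they are all given by one vector. Blow-ups of derivations were studied by
Schioppa~\cite{Sch}.

For maps into $L^1$ on groups see also~\cite{CK2,EGLNN}. Cheeger, Kleiner and
Schioppa~\cite{CKS} proved metric differentiation along curves for arbitrary targets.
That result does not compare points with the same coordinates, which is the purpose of
Theorem~B. Our splitting uses the weak* differential of~\cite{AK} in an elementary form.
The obstacles in~\eqref{eq:defect} are modeled on the connectivity conditions
of~\cite{BL,EB}. The question of which targets a given space differentiates is
discussed in~\cite{CES}.

Section~2 collects the standard tools. The normal is constructed in Section~3, and
Theorem~A is completed in Section~4. Section~5 proves Theorem~B. Section~6 proves
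Theorem~C, and ends with examples and with the questions that we leave open.

\section{Notation and definitions}

Throughout, $(X,d,\mu)$ is a PI space with more than one point. As in~\cite{EGLS}, we
make a bi-Lipschitz change of metric so that $X$ is geodesic. Then
\[
\fint_B|g-g_B|\,d\mu\le C\rad(B)\fint_B\lip g\,d\mu
\]
for all balls $B$ and Lipschitz functions $g$. Here $g_B$ is the mean over $B$, $\lip g$
and $\Lip g$ are the lower and upper pointwise Lipschitz constants, and $\LIP g$ is the
global one. Fix $Q>1$ with $\mu(B(y,r))\ge C^{-1}(r/R)^Q\mu(B(x,R))$ for $y\in B(x,R)$
and $r\le R$. Unless we say otherwise, $C$ depends only on the doubling and Poincar\'e
constants. See~\cite{HKST} for background.

For $u\in L^1_{\rm loc}(X)$ and $W$ open, $V(u,W)$ is the infimum of
$\liminf_i\int_W\lip u_i\,d\mu$ over locally Lipschitz $u_i\to u$ in $L^1_{\rm loc}(W)$.
If it is finite for bounded $W$, we write $u\in BV_{\rm loc}(X)$, and then $V(u,\cdot)$
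extends to a Radon measure~\cite{Mir}. We put $P(E,\cdot)=V(\chi_E,\cdot)$. For a ball
$B$ of radius $r$,
\begin{equation}\label{eq:SP}
\int_B|u-u_B|\,d\mu\le CrV(u,B),\qquad
\Big(\fint_B|u-u_B|^{\frac Q{Q-1}}d\mu\Big)^{\frac{Q-1}Q}\le Cr\frac{V(u,2B)}{\mu(B)}.
\end{equation}
If $E$ has locally finite perimeter, then by~\cite{A} (see also~\cite[Section~2]{EGLS}),
for $P(E,\cdot)$-a.e.\ $x$ and all small balls $B=B(x,r)$,
\begin{equation}\label{eq:Amb}
C^{-1}\mu(B)\le rP(E,B)\le C\mu(B),\qquad
\min\{\mu(B\cap E),\mu(B\setminus E)\}\ge C^{-1}\mu(B).
\end{equation}

The \emph{discrete convolution} of $u$ at scale $s$ is $u^s=\sum_iu_{B_i}\psi_i$. The
balls $B_i$ have radius $s$ and are centered on a maximal $s$-separated set, and
$(\psi_i)$ is a $C/s$-Lipschitz partition of unity subordinate to $(2B_i)$. It satisfies
\begin{equation}\label{eq:conv}
s\sup_{B_i}\Lip u^s+\fint_{B_i}|u-u^s|\,d\mu\le C\fint_{5B_i}|u-u_{5B_i}|\,d\mu.
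\end{equation}

By~\cite{Che}, almost all of $X$ is covered by countably many disjoint \emph{charts}
$(U,\ph)$. Here $U$ is a bounded Borel set and $\ph\colon X\to\R^k$ is $1$-Lipschitz.
Each Lipschitz $g$ has, for a.e.\ $x\in U$, a unique $Dg(x)\in\R^k$ with
$\Lip(g-Dg(x)\cdot\ph)(x)=0$. Put $|\xi|_x=\Lip(\xi\cdot\ph)(x)$. After subdividing the
charts, we have $c_U|\xi|\le|\xi|_x\le|\xi|$ on $U$, with $c_U>0$. Moreover
$\lip g=\Lip g=|Dg|_x$ a.e., the Leibniz and chain rules hold, and $Dg=0$ a.e.\ on each
level set of $g$.

The usual telescoping argument gives, for Lipschitz $g$ and $d=d(y,z)$,
\begin{equation}\label{eq:tel}
|g(y)-g(z)|\le C\sum_{p\in\{y,z\}}\sum_{i\ge-1}
\fint_{B(p,2^{-i}d)}|g-g_{B(p,2^{-i}d)}|\,d\mu.
\end{equation}

\begin{lemma}\label{lem:tel}
Let $w\ge0$ be bounded, with a Lebesgue point at $x$. Let $g$ be Lipschitz with
$\fint_B|g-g_B|\le\rad(B)\fint_{3B}w$ for all balls $B$. Then
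$|g(y)-g(z)|\le Cw(x)d(y,z)+o(r)$ for $y,z\in B(x,r)$, with $o(r)$ independent of
$g,y,z$.
\end{lemma}

\begin{proof}
Fix $\theta>0$. On the triples of the balls in~\eqref{eq:tel} with radius at least
$\theta r$, the mean of $w$ is $w(x)+o(1)$. The other balls contribute at most
$C\theta r\sup w$. Let $r\to0$ and then $\theta\to0$.
\end{proof}

Variation measures need not be doubling, so we select good scales. A sequence $r_n\to0$
is \emph{admissible} for a Radon measure $\lambda$ at a point $x$ of its support if
$\limsup_n\lambda(B(x,Rr_n))/\lambda(B(x,r_n))<\infty$ for each $R\ge1$.

\begin{lemma}\label{lem:adm}
At $\lambda$-a.e.\ $x$ there is an admissible sequence. If $t\in L^1_{\rm loc}(\lambda)$,
then for $\lambda$-a.e.\ $x$, every admissible sequence and every $R\ge1$,
\begin{equation}\label{eq:Leb}
\int_{B(x,Rr_n)}|t-t(x)|\,d\lambda=o\big(\lambda(B(x,r_n))\big).
\end{equation}
\end{lemma}

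\begin{proof}
In a fixed ball, the set where $\lambda(B(x,2^{-j}))<2^{-j(Q+1)}$ is covered by
$O(2^{jQ})$ balls of radius $2^{-j}$ centered in it. So it has $\lambda$-measure
$O(2^{-j})$. By the Borel--Cantelli lemma, $a_j=2^{j(Q+2)}\lambda(B(x,2^{-j}))\to\infty$
for $\lambda$-a.e.\ $x$. The radii $2^{-j}$ with $a_j=\max_{i\le j}a_i$ form an
admissible sequence.

For each integer $M$, the maximal operator over the radii with
$\lambda(B(x,5r))\le M\lambda(B(x,r))$ is of weak type $(1,1)$, by the $5r$-covering
lemma. Hence Lebesgue's theorem holds along such radii. For an admissible sequence, the
radii $Rr_n$ are eventually of this kind for some $M$.
\end{proof}

\section{Vector fields and the normal of a BV function}

A \emph{vector field} $b$ is a Borel map that is $\R^k$-valued on each chart. We write
$|b|_*(x)=\sup\{\xi\cdot b(x):|\xi|_x\le1\}$ and $b(g)=Dg\cdot b$, and $\|b\|$ is the
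essential supremum of $|b|_*$. Let $\mathcal V$ be the space of fields of bounded
support with $\|b\|<\infty$ for which there is $\dv b\in L^\infty(X)$ such that
\[
\int b(\psi)\,d\mu=-\int\psi\dv b\,d\mu
\]
for all compactly supported Lipschitz $\psi$. A point $x\in U$ is a \emph{Lebesgue point}
of $b$ if it is a density point of $U$ and a Lebesgue point of $\chi_Ub$.

Let $u\in BV_{\rm loc}(X)$ and $b\in\mathcal V$. There is a Borel function $t_b$, the
\emph{normal trace}, with $|t_b|\le\|b\|$ and
\begin{equation}\label{eq:GG}
-\int u\,\big(b(\psi)+\psi\dv b\big)\,d\mu=\int\psi\,t_b\,dV(u,\cdot)
\end{equation}
for all such $\psi$. Indeed, for locally Lipschitz $u$ the left side equals
$\int\psi\,b(u)\,d\mu$. By approximation, it is bounded by $\|b\|\sup|\psi|\,V(u,W)$
whenever $\psi$ is supported in the open set $W$. The Riesz and Radon--Nikod\'ym theorems
then give $t_b$. Adding a constant to $u$ does not change~\eqref{eq:GG}.

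The next lemma says that one countable family of fields detects the variation of all BV
functions.

\begin{lemma}\label{lem:fields}
There are $b_1,b_2,\dots\in\mathcal V$ with $\|b_i\|\le1$ such that:
\begin{enumerate}
\item[(a)] $\sup_i|t_{b_i}|\ge C^{-1}$ holds $V(u,\cdot)$-a.e., for every
$u\in BV_{\rm loc}(X)$;
\item[(b)] for $\mu$-a.e.\ $x$ we have
$C^{-1}|\xi|_x\le\sup_i|\xi\cdot b_i(x)|\le|\xi|_x$ for all $\xi\in\R^k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B'$ be a ball of radius $r$ and let $|h|\le1$. By the Poincar\'e inequality,
\[
\Big|\int_{B'}(h-h_{B'})\psi\,d\mu\Big|\le Cr\int_{B'}|D\psi|_x\,d\mu
\]
for Lipschitz $\psi$. The Hahn--Banach theorem, applied in the space of integrable
covector fields on $B'$, gives $b\in\mathcal V$ vanishing off $B'$, with $\|b\|\le1$ and
$\dv b=(Cr)^{-1}(h-h_{B'})\chi_{B'}$. Let $B'$ run over the balls with rational radii and
centers in a countable dense set. Let $h$ run over a countable $L^1(B')$-dense subset of
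$\{|h|\le1\}$. This defines the $b_i$.

Given a ball $B$, choose such a $B'$ with $B\subset B'\subset2B$ and
$\rad B'\le2\rad B$. Apply~\eqref{eq:GG} with a cutoff $\psi$ that equals $1$ on $2B$ and
is supported in $3B$. Taking the supremum over $h$, we obtain
\begin{equation}\label{eq:detect}
\int_B|u-u_B|\,d\mu\le2\int_{B'}|u-u_{B'}|\,d\mu
\le C\rad(B)\int_{3B}\sup_i|t_{b_i}|\,dV(u,\cdot).
\end{equation}
Insert this in~\eqref{eq:conv} and let $s\to0$. We get
$V(u,W')\le C\int_W\sup_i|t_{b_i}|\,dV(u,\cdot)$ for open sets $W'\Subset W$. By
regularity of the measures, (a) follows.

For $u=\xi\cdot\ph$ we have $t_{b_i}\,dV(u,\cdot)=b_i(u)\,d\mu$.
So~\eqref{eq:detect} and Lemma~\ref{lem:tel} give
$|\xi|_x\le C\sup_i|\xi\cdot b_i(x)|$ for a.e.\ $x\in U$. The other inequality in (b) is
$\|b_i\|\le1$. Using rational $\xi$ and continuity, we get (b).
\end{proof}

One consequence is used repeatedly below:
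\begin{equation}\label{eq:weak}
g_n\to g\text{ pointwise},\quad\sup_n\LIP g_n<\infty
\quad\Longrightarrow\quad Dg_n\to Dg\text{ weakly* in }L^\infty(U).
\end{equation}
Indeed, integration by parts shows that $b_i(g_n)\to b_i(g)$ weakly*, and the vectors
$b_i(x)$ span $\R^k$.

\begin{definition}
Let $N$ be a Borel null set such that every $x\notin N$ lies in a chart, is a Lebesgue
point of every $b_i$, and satisfies Lemma~\ref{lem:fields}(b).
\end{definition}

\begin{theorem}\label{thm:normal}
Let $u\in BV_{\rm loc}(X)$. There is a Borel covector field $\nu_u$ on $X\setminus N$,
unique up to $V(u,\cdot)$-null sets, such that for every $b\in\mathcal V$
\[
t_b(x)=\nu_u(x)\cdot b(x)\quad
\text{for $V(u,\cdot)$-a.e.\ Lebesgue point $x\notin N$ of $b$.}
\]
It satisfies $C^{-1}\le|\nu_u(x)|_x\le C$.
\end{theorem}

\begin{proof}
Put $\lambda=V(u,\cdot)$. Suppose that $x$ is a Lebesgue point of $b\in\mathcal V$ with
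$b(x)=0$, and that~\eqref{eq:Leb} holds for $t_b$ along an admissible sequence at $x$. We
claim that $t_b(x)=0$.

Let $B_n=B(x,r_n)$, and let $\psi_n$ be a $1/r_n$-Lipschitz cutoff that equals $1$ on
$B_n$ and $0$ off $2B_n$. By~\eqref{eq:GG}, H\"older's inequality and~\eqref{eq:SP},
\begin{align*}
\Big|\int\psi_nt_b\,d\lambda\Big|
&\le\int_{2B_n}|u-u_{2B_n}|\Big(\frac{|b|_*}{r_n}+|\dv b|\Big)d\mu\\
&\le C\lambda(4B_n)\Big[\Big(\fint_{2B_n}|b|_*^Q\,d\mu\Big)^{1/Q}
+r_n\|\dv b\|_\infty\Big]=o(\lambda(B_n)).
\end{align*}
By~\eqref{eq:Leb}, the left side is at least $(|t_b(x)|-o(1))\lambda(B_n)$. This proves
the claim.

For $\lambda$-a.e.\ $x\notin N$ there is an admissible sequence, and~\eqref{eq:Leb} holds
for all $t_{b_i}$. It then holds for all their finite linear combinations. By the claim,
\[
\sum_ic_ib_i(x)\longmapsto\sum_ic_it_{b_i}(x)
\]
is a well-defined linear form on $\R^k$. Call it $\nu_u(x)$. It is determined by the
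first $k$-tuple of the $b_i(x)$ that is a basis, so it is Borel and unique. Its bounds
follow from Lemma~\ref{lem:fields}. For general $b$, add $t_b$ to the countable list.
Then apply the claim to $b-\sum_ic_ib_i$, where $\sum_ic_ib_i(x)=b(x)$.
\end{proof}

We write $\nu_E$ for $\nu_{\chi_E}$.

\section{Asymptotic limits with constant normal}

Fix $x\notin N$ in a chart $(U,\ph)$. In this section constants may depend on $U$. Let
$r_n\to0$, $B_n=B(x,r_n)$ and $\mu_n=\mu/\mu(B_n)$. Along a subsequence, the spaces
$X_n=(X,d/r_n,x,\mu_n)$ converge in the pointed measured Gromov--Hausdorff sense to a
geodesic PI space $(X_\infty,d_\infty,x_\infty,\mu_\infty)$;
see~\cite[Chapter~11]{HKST}. We realize the convergence inside one proper metric space
$Z$. For functions $g_n$ on $X_n$, we write $g_n\to g$ if $g_n(y_n)\to g(y)$ whenever
$y_n\to y$. We may assume that $(\ph-\ph(x))/r_n\to\ph_\infty$. Put $D_ng=r_n\chi_UDg$.

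For $1\le j\le k$, let $b^{(j)}$ be a linear combination of the $b_i$ whose value at $x$
is the $j$th basis vector. As $x$ is a Lebesgue point of these fields, there is a bounded
function $\theta$ with
\begin{equation}\label{eq:theta}
|b^{(j)}(\psi)-\chi_U(D\psi)_j|\le\theta\LIP\psi\quad\text{a.e.},
\qquad\lim_{r\to0}\fint_{B(x,r)}\theta^Q\,d\mu=0.
\end{equation}
If $\psi$ vanishes off $B(x,r)$ and $r$ is small, then $|\psi|\le2r\LIP\psi$. Integration
by parts therefore gives, uniformly in such $\psi$,
\begin{equation}\label{eq:divfree}
\Big|\int_UD\psi\,d\mu\Big|\le o(1)\,\mu(B(x,r))\LIP\psi\qquad\text{as }r\to0.
\end{equation}

\begin{proposition}\label{prop:Dinf}
Along a further subsequence there is a linear map $D_\infty$, from Lipschitz functions on
$X_\infty$ to $L^\infty(X_\infty;\R^k)$, such that
\[
D_ng_n\,d\mu_n\overset*\rightharpoonup D_\infty g\,d\mu_\infty
\]
whenever the $g_n$ are uniformly Lipschitz on $X_n$ and $g_n\to g$. We have
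$D_\infty(\xi\cdot\ph_\infty)=\xi$, and
\begin{equation}\label{eq:parts}
\int\eta\,D_\infty g\,d\mu_\infty=-\int g\,D_\infty\eta\,d\mu_\infty
\end{equation}
for compactly supported Lipschitz $\eta$. If $\ph_\infty$ is a chart map on all of
$X_\infty$, then $D_\infty$ is the corresponding Cheeger differential.
\end{proposition}

\begin{proof}
Let $\eta$ be Lipschitz and compactly supported in $Z$. By~\eqref{eq:divfree},
\begin{equation}\label{eq:partsn}
\int\eta\,D_ng_n\,d\mu_n=-\int g_n\,D_n\eta\,d\mu_n+o(1).
\end{equation}
Take a countable family of $1$-Lipschitz functions on $Z$ that is dense, for locally
uniform convergence, among all of them. Pass to a subsequence along which $D_ng\,d\mu_n$
converges for each $g$ in the family. The right side of~\eqref{eq:partsn} is controlled
by the supremum of $|g_n|$ on the support of $\eta$. Hence the limit exists for every
sequence $g_n\to g$ as in the statement, and it depends only on $g|_{X_\infty}$. It has
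bounded density because $D_ng_n$ is bounded. The two identities follow in the limit.

By~\eqref{eq:parts}, $D_\infty$ is local on open sets and is weakly* continuous as
in~\eqref{eq:weak}. For the discrete convolutions of $g$ on $X_\infty$, linearity,
locality and the Poincar\'e inequality give $|D_\infty g^s|\le C\fint_{5B_i}\Lip g$ on
$B_i$. Letting $s\to0$, we get $|D_\infty g|\le C\Lip g$ a.e. Apply this to
$g-\xi\cdot\ph_\infty$ for rational $\xi$ to obtain the last assertion.
\end{proof}

From now on a \emph{tangent space} at $x$ is understood to carry $\ph_\infty$ and
$D_\infty$. For $u\in BV_{\rm loc}(X)$ and $\lambda=V(u,\cdot)$, put
\[
u_n=\frac{\mu(B_n)}{r_n\lambda(B_n)}(u-u_{B_n}),\qquad\pi_n=\frac\lambda{\lambda(B_n)}.
\]
Thus $\pi_n$ is the variation measure of $u_n$ in $X_n$.

\begin{theorem}\label{thm:blowup}
Let $u\in BV_{\rm loc}(X)$. For $\lambda$-a.e.\ $x\notin N$, every admissible sequence has
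a subsequence along which a tangent space exists,
$u_n\,d\mu_n\overset*\rightharpoonup u_\infty\,d\mu_\infty$ and
$\pi_n\overset*\rightharpoonup\pi_\infty\ne0$. All such limits satisfy
\begin{equation}\label{eq:const}
\int u_\infty D_\infty\psi\,d\mu_\infty=-\nu_u(x)\int\psi\,d\pi_\infty
\end{equation}
for compactly supported Lipschitz $\psi$. If $u=\chi_E$, then at $\lambda$-a.e.\
$x\notin N$ every sequence $r_n\to0$ is admissible, and the formula in Theorem~A holds
with $\pi=\lim_nr_nP(E,\cdot)/\mu(B_n)$.
\end{theorem}

\begin{proof}
Take $x$ as in the proof of Theorem~\ref{thm:normal}. By admissibility
and~\eqref{eq:SP}, the measures $\pi_n$ and the $L^{Q/(Q-1)}(\mu_n)$ norms of $u_n$ are
bounded on bounded sets. So the limits exist along a subsequence, and $\pi_\infty\ne0$
because $\pi_n(B_n)=1$.

Extend $\psi$ to a compactly supported Lipschitz function on $Z$, and apply~\eqref{eq:GG}
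to $b^{(j)}$, $1\le j\le k$. We replace $b^{(j)}(\psi)$ by $\chi_U(D\psi)_j$
using~\eqref{eq:theta} and H\"older's inequality. We replace $t_{b^{(j)}}$ by its value
$\nu_u(x)_j$ at $x$ using~\eqref{eq:Leb}. After rescaling, the divergence term is
$O(r_n)$. Hence
\begin{equation}\label{eq:pre}
\int u_nD_n\psi\,d\mu_n+\nu_u(x)\int\psi\,d\pi_n\to0.
\end{equation}

To pass to the limit in the product, let $u_n^s$ be the discrete convolution of $u_n$ in
$X_n$, for $s=1,\frac12,\frac13,\dots$ By~\eqref{eq:conv}, for fixed $s$ these functions
are uniformly bounded and uniformly Lipschitz on bounded sets. So we may assume that
$u_n^s\to v^s$. On a fixed ball, $\int|u_n-u_n^s|\,d\mu_n=O(s)$ uniformly in $n$, and
therefore $\int|u_\infty-v^s|\,d\mu_\infty=O(s)$. Also
$\int u_n^sD_n\psi\,d\mu_n\to\int v^sD_\infty\psi\,d\mu_\infty$. Letting $n\to\infty$ and
then $s\to0$ in~\eqref{eq:pre} gives~\eqref{eq:const}.

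Let $u=\chi_E$. By~\eqref{eq:Amb} all sequences are admissible, and we may assume that
$\mu(B_n)/(r_nP(E,B_n))\to a\in(0,\infty)$. By~\cite[Theorem~C]{EGLS}, at a.e.\ such $x$
the limit of $\chi_E\,d\mu_n$ has the form $\chi_{E_\infty}d\mu_\infty$. So
$u_\infty-a\chi_{E_\infty}$ is constant and $\pi_\infty=a\pi$. Now use~\eqref{eq:const}
and~\eqref{eq:parts}.
\end{proof}

We measure flatness by
\[
\beta_E(x,r)=\frac{\mu\big((E\triangle H_x)\cap B(x,r)\big)}{\mu(B(x,r))},\qquad
H_x=\{y:\nu_E(x)\cdot(\ph(y)-\ph(x))>0\}.
\]
Thin slabs are negligible here. For $x\notin N$, $|\ell|=1$ and
$h=\ell\cdot(\ph-\ph(x))$, we have
\begin{equation}\label{eq:slab}
\limsup_{r\to0}\frac{\mu(B(x,r)\cap\{|h|\le\tau r\})}{\mu(B(x,r))}\le C\tau.
\end{equation}
To see this, truncate $h$ at $\pm2\tau r$ and multiply it by a cutoff between $B(x,r)$
and $B(x,2r)$. Then take the $\ell$-component of~\eqref{eq:divfree}.

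\begin{corollary}\label{cor:rect}
Suppose that $\ph|_U$ is bi-Lipschitz, and let $E$ have locally finite perimeter. Then
$\beta_E(x,r)\to0$ for $P(E,\cdot)$-a.e.\ $x\in U\setminus N$.
\end{corollary}

\begin{proof}
As $x$ is a density point of $U$, the map $\ph_\infty$ is bi-Lipschitz. For
$F\in C_c^\infty(\R^k)$ we have $D_\infty(F\circ\ph_\infty)=\nabla F\circ\ph_\infty$.
By~\eqref{eq:parts}, $\ph_\infty$ pushes $\mu_\infty$ to a multiple of Lebesgue measure.
By Theorem~\ref{thm:blowup}, $\ph_\infty(E_\infty)$ has constant normal $\nu_E(x)$ in
$\R^k$, so it is a half-space. Its boundary contains $0$ by~\eqref{eq:Amb}. This holds for
every tangent space, and~\eqref{eq:slab} finishes the proof.
\end{proof}

\section{Asymptotics of Lipschitz maps into $L^1$}

\subsection{Splitting the target}

Let $f\colon X\to L^1(\Omega,m)$ be Lipschitz, and fix a chart $(U,\ph)$. Since $f(X)$ is
separable, we may assume that $m$ is $\sigma$-finite and that its $\sigma$-algebra is
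generated by finite partitions $\mathcal P_1,\mathcal P_2,\dots$, each refining the
previous one. Write $\|\cdot\|_S$ for the norm of $L^1(S)$, and put
$f_S(y)=\int_Sf(y)\,dm$. For $S\in\mathcal P_j$, as $i\to\infty$,
\begin{equation}\label{eq:exh}
\sum_{S'\in\mathcal P_i,\ S'\subset S}|f_{S'}(y)-f_{S'}(z)|\ \nearrow\ \|f(y)-f(z)\|_S.
\end{equation}
Every signed sum $\sum_{S\in\mathcal P_j}\pm f_S$ has Lipschitz constant at most
$\LIP f$. Hence the increasing limits
\begin{equation}\label{eq:semi}
\|v\|_x=\lim_j\sum_{S\in\mathcal P_j}|v\cdot Df_S(x)|,\qquad
T_S(x)=\lim_i\sum_{S'\in\mathcal P_i,\ S'\subset S}|Df_{S'}(x)|
\end{equation}
are essentially bounded functions of $x\in U$. Put $T=T_\Omega$. Then
$T=\sum_{S\in\mathcal P_j}T_S$ for each $j$, and
\begin{equation}\label{eq:gap}
\rho_j:=\sum_{S\in\mathcal P_j}(T_S-|Df_S|)\to0\quad\text{a.e.\ on }U.
\end{equation}
Let $\ell_S=Df_S/|Df_S|$, with $\ell_S$ a fixed unit vector where $Df_S=0$.

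\begin{lemma}\label{lem:split}
Let $S\in\mathcal P_j$, $y\in X$, $|\ell|=1$ and $g=\|f(\cdot)-f(y)\|_S$. Then, a.e.\ on
$U$, we have $|Dg|\le T_S$ and
\[
\dist\big(Dg,[-T_S,T_S]\,\ell\big)\le\sqrt{2T_S(T_S-\ell\cdot Df_S)}.
\]
\end{lemma}

\begin{proof}
The sum in~\eqref{eq:exh}, as a function of $z$, has differential
$\sum a_{S'}Df_{S'}$ with $|a_{S'}|\le1$. Its length is at most $T_S$. Its distance from
$(\sum a_{S'}|Df_{S'}|)\,\ell$ is at most
\[
\sum|Df_{S'}||\ell_{S'}-\ell|
\le T_S^{1/2}\Big(\sum|Df_{S'}||\ell_{S'}-\ell|^2\Big)^{1/2}
=T_S^{1/2}\Big(2\sum|Df_{S'}|-2\ell\cdot Df_S\Big)^{1/2}.
\]
Both constraints are closed and convex, so they pass to the limit by~\eqref{eq:weak}.
\end{proof}

\begin{remark}\label{rem:canon}
Up to null sets, $\|\cdot\|_x$ depends only on the pseudometric
$d_f(y,z)=\|f(y)-f(z)\|_\Omega$. Indeed, the same proof gives
$|v\cdot Dg(x)|\le\|v\|_x$ a.e.\ for $g=d_f(\cdot,y)$. This extends to every $g$ that is
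$1$-Lipschitz for $d_f$, since $g$ is a limit of finite minima of the functions
$g(y)+d_f(\cdot,y)$. The choices $g=\sum\pm f_S$ show that $\|v\|_x$ is the least such
bound.
\end{remark}

\subsection{Functions whose differential has almost constant direction}

Testing~\eqref{eq:defect} with a geodesic shows that the infimum is less than $3d(y,z)$.
So only curves of length less than $3d(y,z)/\delta$ matter, and
\begin{equation}\label{eq:ebasic}
\delta\,d(y,z)\le e^\ell_\delta(y,z)\le3d(y,z),\qquad
|e^\ell_\delta(y,z)-e^{\ell'}_\delta(y,z)|\le4\delta^{-1}|\ell-\ell'|\,d(y,z).
\end{equation}
It is essential in the next lemma that $C$ does not depend on $L$.

\begin{lemma}\label{lem:curves}
Given $0<\delta<1$ and $L\ge1$, there is $\eta>0$ with the following property. Let $g$ be
$L$-Lipschitz, let $h=\ell\cdot\ph$ with $|\ell|=1$, and let $d=d(y,z)>0$. Suppose that
\[
A_0=\Big\{p\in B(y,20d/\delta):\min_{|a|\le1}\Lip(g-ah)(p)>\delta\Big\}
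\]
has measure at most $\eta\mu(B(y,d))$. Then
$|g(y)-g(z)|\le|h(y)-h(z)|+Ce^\ell_\delta(y,z)$.
\end{lemma}

\begin{proof}
Write $e=e^\ell_\delta(y,z)$ and $B=B(y,4d/\delta)$. Let $A$ be the union of $A_0$ and
the set where the Hardy--Littlewood maximal function of $\chi_{A_0}$ exceeds $1/L$. Then
$\mu(A)\le CL\eta\mu(B(y,d))$. On balls centered in $B\setminus A$ with radius at most
$16d/\delta$, the mean of $\Lip g$ is at most $3$. By~\eqref{eq:tel}, $g$ is
$C_1$-Lipschitz on $B\setminus A$, with $C_1\ge1$ independent of $L$ and $\delta$. Let
$\tilde g$ be a $C_1$-Lipschitz extension of $g|_{B\setminus A}$.

Choose $\eta$ so small that $\mu(A)\le\delta\mu(B(y,d))$, and that $A$ contains neither
of the balls of radius $\delta d/(L+C_1)$ about $y$ and $z$. Then
$|g-\tilde g|\le\delta d\le e$ at $y$ and at $z$. By~\eqref{eq:defect}, there is a unit
speed curve $\gamma$ in $B$ from $y$ to $z$ with
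\[
\big(\Var(h\circ\gamma)-|h(y)-h(z)|\big)+\delta\len\gamma+\int_\gamma\chi_A\,ds\le2e.
\]
All three terms are nonnegative. For a.e.\ $t$ with $\gamma(t)\notin A$,
\[
|(\tilde g\circ\gamma)'(t)|=|(g\circ\gamma)'(t)|\le|(h\circ\gamma)'(t)|+\delta.
\]
Elsewhere $|(\tilde g\circ\gamma)'|\le C_1$. Integrating, we get
$|\tilde g(y)-\tilde g(z)|\le|h(y)-h(z)|+2C_1e$.
\end{proof}

\subsection{The differentiation theorem}

Call $x\in U\setminus N$ \emph{regular} for $f$ if $T(x)<\infty$ and, for all
$S\in\bigcup_j\mathcal P_j$, the function $f_S$ is differentiable at $x$ and $x$ is a
Lebesgue point of $\chi_UDf_S$ and of $\chi_UT_S$. Almost every point of $U$ is regular.

\begin{theorem}\label{thm:L1}
At each regular point $x$ there is a measure $\sigma_x$ on $S^{k-1}$ of mass $T(x)$ such
that the seminorm~\eqref{eq:semi} is $\|v\|_x=\int|\ell\cdot v|\,d\sigma_x(\ell)$, and
the inequalities of Theorem~B hold.
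\end{theorem}

\begin{proof}
We evaluate $T$, $T_S$, $\ell_S$ and $\rho_j$ at $x$, and write
$\Delta\ph=\ph(y)-\ph(z)$. Let $\sigma_x$ be a weak* limit point of the measures
$\sigma_j=\sum_{S\in\mathcal P_j}T_S\delta_{\ell_S}$. By~\eqref{eq:gap} it represents
$\|\cdot\|_x$. For each $j$,
\[
d_f(y,z)\ge\sum_{S\in\mathcal P_j}|f_S(y)-f_S(z)|
=\sum_{S\in\mathcal P_j}|Df_S(x)\cdot\Delta\ph|+o(r).
\]
The first limit in~\eqref{eq:semi} is uniform for $|v|\le1$. This gives the lower bound.

For the upper bound fix $\delta$ and $j$, and put
$\kappa_S=\sqrt{2T_S(T_S-|Df_S(x)|)}$. By the Cauchy--Schwarz inequality,
$\sum_{S\in\mathcal P_j}\kappa_S\le\sqrt{2T\rho_j}$. Call $S$ \emph{good} if
$\kappa_S<\delta T_S$, and \emph{bad} otherwise. Then
\begin{equation}\label{eq:bad}
\sum_{S\text{ bad}}T_S\le\delta^{-1}\sqrt{2T\rho_j}.
\end{equation}
For every $S$, Lemmas~\ref{lem:split} and~\ref{lem:tel} give
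\begin{equation}\label{eq:crude}
\|f(y)-f(z)\|_S\le CT_S\,d(y,z)+o(r).
\end{equation}

Let $S$ be good, and put $g=T_S^{-1}\|f(\cdot)-f(y)\|_S$. By Lemma~\ref{lem:split} and the
regularity of $x$, we have $\min_{|a|\le1}\Lip(g-a\,\ell_S\cdot\ph)\le\delta$ a.e.\
outside a set of density zero at $x$. This set does not depend on $y$. So for fixed
$\theta>0$ and small $r$, Lemma~\ref{lem:curves} applies to all $y,z\in B(x,r)$ with
$d(y,z)\ge\theta r$. Closer pairs are covered by the Lipschitz bound on $f$. As $\theta$
is arbitrary,
\[
\|f(y)-f(z)\|_S\le T_S\big(|\ell_S\cdot\Delta\ph|+Ce^{\ell_S}_\delta(y,z)\big)+o(r).
\]
Now sum over the finitely many $S\in\mathcal P_j$:
\[
d_f(y,z)\le\int\big(|\ell\cdot\Delta\ph|+Ce^\ell_\delta(y,z)\big)\,d\sigma_j(\ell)
+C\delta^{-1}\sqrt{T\rho_j}\;r+o(r).
\]
By~\eqref{eq:ebasic}, the integrands divided by $r$ are uniformly bounded and uniformly
Lipschitz in $\ell$. Along the chosen subsequence of $j$, replacing $\sigma_j$ by
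$\sigma_x$ therefore costs at most $\eps_jr$, with $\eps_j\to0$. Let $r\to0$ and then
$j\to\infty$.
\end{proof}

Put
\[
\Delta_f(x,r)=\frac1r\sup_{y,z\in B(x,r)}\big|d_f(y,z)-\|\ph(y)-\ph(z)\|_x\big|,\qquad
\bar e^{\,\ell}_\delta(x,r)=\frac1r\sup_{y,z\in B(x,r)}e^\ell_\delta(y,z).
\]
We call $f$ \emph{differentiable at $x$} if $\Delta_f(x,r)\to0$ as $r\to0$. We call it
\emph{differentiable in measure} if $\Delta_f(\cdot,r)\to0$ in measure on each chart.

\begin{definition}
Hyperplanes are \emph{asymptotically connected} if
$\lim_{\delta\to0}\limsup_{r\to0}\bar e^{\,\ell}_\delta(x,r)=0$ for a.e.\ $x$ and all
$\ell$. They are \emph{asymptotically connected in the mean} if, for each chart,
\[
\lim_{\delta\to0}\limsup_{r\to0}\int_U\sup_\ell\bar e^{\,\ell}_\delta(x,r)\,d\mu(x)=0.
\]
\end{definition}

\begin{corollary}\label{cor:L1}
If hyperplanes are asymptotically connected, then every Lipschitz map $X\to L^1$ is
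differentiable a.e. If moreover $X$ has a bi-Lipschitz embedding into $L^1$, then almost
all of $X$ is covered by countably many bi-Lipschitz images of subsets of Euclidean
spaces. If hyperplanes are asymptotically connected in the mean, then every Lipschitz map
$X\to L^1$ is differentiable in measure.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:L1},
$\Delta_f(x,r)\le C\int\bar e^{\,\ell}_\delta(x,r)\,d\sigma_x(\ell)+o(1)$. The functions
$\Delta_f$, $\bar e^{\,\ell}_\delta$ and $T$ are bounded on $U$. So the first and last
claims follow from Fatou's lemma and dominated convergence. If $f$ is bi-Lipschitz and
differentiable at $x$, then for some integer $M$ we have $d(x,y)\le M|\ph(x)-\ph(y)|$ on
$B(x,1/M)$. Sort the points by $M$, and divide them into sets of diameter less than
$1/M$. On each of these sets $\ph$ is bi-Lipschitz.
\end{proof}

The obstruction can also be seen on tangent spaces.

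\begin{proposition}\label{prop:wave}
Suppose that $f$ is not differentiable at the regular point $x$. Then there are a tangent
space at $x$, a unit vector $\ell$ and a Lipschitz function $g$ on $X_\infty$ such that
$D_\infty g\in[-1,1]\ell$ a.e., but
$|g(y)-g(z)|>|\ell\cdot(\ph_\infty(y)-\ph_\infty(z))|$ for some $y,z$.
\end{proposition}

\begin{proof}
There are $c>0$, $r_n\to0$ and $y_n,z_n\in B(x,r_n)$ with
$d_f(y_n,z_n)\ge\|\ph(y_n)-\ph(z_n)\|_x+cr_n$. Pass to a tangent space such that
$y_n\to y$, $z_n\to z$ and $r_n^{-1}\|f(\cdot)-f(y_n)\|_S\to g_S$ for every $S$.
By~\eqref{eq:crude} and Lemma~\ref{lem:split}, we have $\LIP g_S\le CT_S$ and
$\dist(D_\infty g_S,[-T_S,T_S]\ell_S)\le\kappa_S$. Given $\delta$, take $j$ large.
By~\eqref{eq:gap} and~\eqref{eq:bad}, some good $S\in\mathcal P_j$ satisfies
\[
g_S(z)/T_S\ge|\ell_S\cdot(\ph_\infty(y)-\ph_\infty(z))|+c/(2T).
\]
Also $g_S(y)=0$. Let $\delta\to0$, and take a limit $(g,\ell)$ of $(g_S/T_S,\ell_S)$. The
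weak* continuity of $D_\infty$ gives $D_\infty g\in[-1,1]\ell$.
\end{proof}

\section{Flatness of asymptotic limits}

\subsection{Flatness is equivalent to differentiability}

\begin{definition}
Let $(\Omega,m)$ be a countably generated $\sigma$-finite measure space. A \emph{test
family} is a family of sets $E_\omega\subset X$ such that $\{(y,\omega):y\in E_\omega\}$
is product measurable and, for some $L$,
\[
\int P(E_\omega,W)\,dm(\omega)\le L\mu(W)\quad\text{for all open }W\subset X.
\]
We put $d\Lambda(x,\omega)=dP(E_\omega,x)\,dm(\omega)$.
\end{definition}

Since $\Lambda(N\times\Omega)=0$, the normal $\nu(x,\omega)=\nu_{E_\omega}(x)$ exists
$\Lambda$-a.e. It has a jointly measurable version, because the traces $t_{b_i}$ can be
taken as Radon--Nikod\'ym derivatives with respect to $\Lambda$.

We recall the correspondence with Lipschitz maps from~\cite{CK1}. Given a test family and
a ball $B_0$, put
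\begin{equation}\label{eq:assoc}
f(y)(\omega)=\chi_{E_\omega}(y)-(\chi_{E_\omega})_{B_0}.
\end{equation}
By~\eqref{eq:SP}, $\fint_B\|f-f_B\|_\Omega\,d\mu\le CL\rad B$ for all balls $B$. By
telescoping, $f$ agrees a.e.\ with a Lipschitz map into $L^1(m)$. Conversely, let $F$ be a
Lipschitz map into $L^1(m)$, and view it as a measurable function of $(y,\omega)$.
Discrete convolution and Fatou's lemma give
$\int V(F(\cdot,\omega),W)\,dm\le C\LIP F\,\mu(W)$. By the coarea formula~\cite{Mir}, the
sets $\{F(\cdot,\omega)>t\}$ form a test family for the measure $dm\,dt$. Its
map~\eqref{eq:assoc} has $d_f=d_F$. By Remark~\ref{rem:canon} and
Corollary~\ref{cor:L1}, Theorem~C therefore follows from the next result.

\begin{theorem}\label{thm:flat}
Let $(E_\omega)$ be a test family, let $f$ be given by~\eqref{eq:assoc}, and let
$(U,\ph)$ be a chart. Then, as $r\to0$, $\Delta_f(\cdot,r)\to0$ in $\mu$-measure on $U$ if
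and only if $\beta_{E_\omega}(x,r)\to0$ in $\Lambda$-measure on $U\times\Omega$.
\end{theorem}

\begin{proof}
Constants may depend on $U$ and $L$. We use the notation of Section~5. Put
$\ell_j(x,\omega)=\ell_S(x)$ for $\omega\in S\in\mathcal P_j$, and $n=\nu/|\nu|$.

\emph{Step 1: $\ell_j\to n$ holds $\Lambda$-a.e.\ on $U\times\Omega$.}
Integrating~\eqref{eq:GG} over $\omega\in S$ gives
$\int\psi\,b_i(f_S)\,d\mu=\int_{X\times S}\psi\,\nu\cdot b_i\,d\Lambda$. The $b_i(x)$ span
$\R^k$, so $\int_ADf_S\,d\mu=\int_{A\times S}\nu\,d\Lambda$ for Borel sets $A\subset U$.
Consider the conditional expectation of $\nu$, for the finite measure
$\Lambda|_{U\times\Omega}$, given $x$ and the cell of $\mathcal P_j$ containing $\omega$.
Where it is nonzero, its direction is $\ell_j$. The martingale convergence theorem proves
the claim.

\emph{Step 2: a reformulation of differentiability.} We count the pairs that $E_\omega$
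separates in the wrong order. Put
\[
W_j(x,r,\omega)=\fint_{B(x,r)}\fint_{B(x,r)}\chi_{E_\omega}(y)\,
\chi_{X\setminus E_\omega}(z)\,
\chi_{\{\ell_j(x,\omega)\cdot(\ph(z)-\ph(y))\ge0\}}\,d\mu(y)\,d\mu(z),
\]
\[
I_j(r)=\frac1r\int_U\int_\Omega W_j(x,r,\omega)\,dm\,d\mu.
\]
By~\eqref{eq:SP},
\begin{equation}\label{eq:Wiso}
W_j(x,r,\omega)\le Cr\frac{P(E_\omega,B(x,r))}{\mu(B(x,r))},\qquad\text{so}\qquad
\int W_j\,dm\le Cr.
\end{equation}
Let $x$ be regular, and put $q_S(y,z)=m\{\omega\in S:y\in E_\omega,\ z\notin E_\omega\}$.
For a.e.\ $y,z\in B(x,r)$, the sum of $q_S(z,y)$ and $q_S(y,z)$ is $\|f(y)-f(z)\|_S$.
Their difference is $f_S(z)-f_S(y)=Df_S(x)\cdot(\ph(z)-\ph(y))+o(r)$. Hence, if
$\ell_S(x)\cdot(\ph(z)-\ph(y))\ge0$,
\[
\|f(y)-f(z)\|_S-|Df_S(x)\cdot\Delta\ph|=2q_S(y,z)+o(r).
\]
The left side is symmetric in $y$ and $z$. Summing over $S$ and averaging over
$B(x,r)\times B(x,r)$, we get
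\[
2\int W_j\,dm-o(r)
\le\fint\!\!\fint\Big(d_f(y,z)-\sum_{S\in\mathcal P_j}|Df_S(x)\cdot\Delta\ph|\Big)
\le4\int W_j\,dm+o(r).
\]
The function $d_f(y,z)-\|\Delta\ph\|_x$ is $C$-Lipschitz and at least $-o(r)$. By
doubling, its supremum is small compared with $r$ exactly when its mean is.
Using~\eqref{eq:semi} and dominated convergence, we conclude that
$\Delta_f(\cdot,r)\to0$ in measure on $U$ if and only if
\begin{equation}\label{eq:I}
\lim_{j\to\infty}\limsup_{r\to0}I_j(r)=0.
\end{equation}

\emph{Step 3: good points.} Fix $\tau,\eps\in(0,1)$, and let $j$ be large. We use Step~1,
\eqref{eq:Amb}, \eqref{eq:slab} and Lusin's theorem for the finitely many functions
$\ell_S$. They give a compact set $K\subset U$, a set $G\subset K\times\Omega$ and
$r_0>0$ with
\[
\mu(U\setminus K)+\Lambda((U\times\Omega)\setminus G)<\eps,
\]
such that the following hold for $(x,\omega)\in G$, $r<r_0$ and $B=B(x,r)$:
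\begin{itemize}
\item $\mu(K\cap B)\ge\frac12\mu(B)$, and $|\ell_j(x',\omega)-n(x,\omega)|\le\tau$ for all
$x'\in K\cap B$;
\item the bounds~\eqref{eq:Amb} hold for $E_\omega$ and $B$;
\item with $h=n(x,\omega)\cdot(\ph-\ph(x))$, the slab $B\cap\{|h|\le3\tau r\}$ has
measure at most $C_1\tau\mu(B)$.
\end{itemize}
From now on $r<r_0/2$.

\emph{Step 4: \eqref{eq:I} implies flatness.} Let $(x,\omega)\in G$ and
$\beta_{E_\omega}(x,r)>(C_1+2)\tau$. Then one of the sets
$B\cap\{h>3\tau r\}\setminus E_\omega$ and $B\cap\{h<-3\tau r\}\cap E_\omega$ has measure
at least $\tau\mu(B)$. In the first case, pair its points $z$ with the points
$y\in E_\omega\cap B(x,\tau r)$. In the second case, pair its points $y$ with the points
$z\in B(x,\tau r)\setminus E_\omega$. In both cases $h(z)-h(y)\ge2\tau r$. So
$\ell_j(x',\omega)\cdot(\ph(z)-\ph(y))\ge0$ for every $x'\in K\cap B$, and hence
$W_j(x',2r,\omega)\ge\tau^{Q+1}/C$.

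Average this over $x'\in K\cap B$ and integrate with respect to $\Lambda$.
By~\eqref{eq:Amb}, the section $G_\omega$ satisfies
$P(E_\omega,G_\omega\cap B(x',r))\le C\mu(B(x',r))/r$ for all $x'$. So Fubini's theorem
gives
\[
\Lambda\big\{(x,\omega)\in U\times\Omega:\beta_{E_\omega}(x,r)>(C_1+2)\tau\big\}
\le\eps+C\tau^{-Q-1}I_j(2r).
\]
Let $r\to0$, then $j\to\infty$, and then $\eps\to0$.

\emph{Step 5: flatness implies~\eqref{eq:I}.} Let
$G^r=\{(x,\omega)\in G:\beta_{E_\omega}(x,2r)\le\tau\}$, and let $x'\in K$. Suppose first
that $(x,\omega)\in G^r$ for some $x\in B(x',r)$. A pair counted by $W_j(x',r,\omega)$ has
$h(z)-h(y)\ge-2\tau r$. So $y$ or $z$ lies in $E_\omega\triangle H_x$ or in
$\{|h|\le6\tau r\}$. Together with~\eqref{eq:Amb}, this gives
\[
W_j(x',r,\omega)\le C\tau\le C\tau\,r\,\frac{P(E_\omega,B(x',2r))}{\mu(B(x',r))}.
\]
Otherwise $B(x',r)\times\{\omega\}$ misses $G^r$, and we use the first inequality
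in~\eqref{eq:Wiso}. On $U\setminus K$ we use the second one. With $K_r$ the
$r$-neighborhood of $K$, we obtain
\[
I_j(r)\le C\tau+C\Lambda\big((K_r\times\Omega)\setminus G^r\big)+C\eps.
\]
Now $\Lambda((K_r\setminus K)\times\Omega)\le L\mu(K_r\setminus K)\to0$, and
$\Lambda(G\setminus G^r)\to0$ by assumption. So $\limsup_{r\to0}I_j(r)\le C(\tau+\eps)$
for all large $j$, which proves~\eqref{eq:I}.
\end{proof}

\subsection{Concluding remarks}

\begin{example}\label{ex:carnot}
Let $X$ be a Carnot group of step $s$, and let $\ph$ be the projection to the first
layer. We check that hyperplanes are asymptotically connected. Let $y$ be the identity
and $d(y,z)=1$. Write $z=\exp(\ph(z))\,w$, with $w$ in the commutator subgroup. Lift $w$
to a bounded element $\tilde w$ of the commutator subgroup of the free Carnot group of
the same rank and step.

Let $\Phi$ be the automorphism of the free group that multiplies $\ell$ by $\eps$ and
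$\ell^\perp$ by $\eps^{-s}$. Such anisotropic dilations are also used in~\cite{Ver}.
Every nonzero bracket contains a factor from $\ell^\perp$, so $\Phi^{-1}\tilde w$ stays
bounded. Apply $\Phi$ to a geodesic ending at $\Phi^{-1}\tilde w$, and project the result
to $X$. Preceded by a horizontal segment, this gives a curve $\gamma$ from $y$ to $z$ with
\[
\len\gamma\le C\eps^{-s},\qquad
\Var(\ell\cdot\ph\circ\gamma)\le|\ell\cdot\ph(z)|+C\eps.
\]
A random small left translate of $\gamma$ has endpoints within $\eps$ of $y$ and $z$, and
its expected length in $A$ is at most $C(\eps)\mu(A)$. So $e_\delta^\ell\le C\eps\,d$ for
small $\delta$.

By Proposition~\ref{prop:wave}, the same curves give differentiability into $L^1$ on any
PI space whose tangents at a.e.\ point are Carnot groups with Haar measure and with
$\ph_\infty$ the projection. For the groups themselves, this can also be obtained by
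combining~\cite{Ver} with the method of~\cite{CK1}.
\end{example}

\begin{example}\label{ex:laakso}
Fix an integer $M\ge3$ and let $\Gamma=(\mathbb Z/2)^{\mathbb N}$. Laakso's PI space
$Y$~\cite{La} is the quotient of $[0,1]\times\Gamma$ in which the $j$th digit may be
changed at the heights in $M^{-j}\mathbb Z\setminus M^{1-j}\mathbb Z$. It embeds in
$L^1$~\cite{CK3}. Every small ball contains two points of equal height at distance
comparable to its radius, so the embedding is not differentiable in measure. Thus the
error term in Theorem~B is needed. By Theorem~C, $Y$ has a test family that is not
asymptotically flat, although its limits have constant normal.
\end{example}

\begin{example}
The conclusions of Theorem~C also hold on spaces of non-integer dimension. The compact
group $\Gamma$ acts on $Y$ by measure-preserving isometries. Let $X=(Y\times Y)/\Gamma$,
for the diagonal action. This is $[0,1]^2\times\Gamma$, where the $j$th digit may be
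changed on a grid $L_j$ of mesh about $M^{-j}$; compare~\cite{CK4}. It is Ahlfors regular
of dimension $2+\log2/\log M$.

It is a PI space. Indeed, for $p\in Y\times Y$ let $a(r)$ be the Haar measure of
$\{g:d(gp,p)<r\}$. Then $a(2r)\le Ca(r/2)$ by doubling. The measure on $B(p,r)$ projects
to a density that is at most $a(2r)$, and at least $a(r/2)$ on the ball of radius $r/2$.
So the Poincar\'e inequality descends to $X$. The projection $\ph$ to the square is a
chart map: average a Lipschitz function over the digits beyond the $J$th, apply
Rademacher's theorem, and let $J\to\infty$ using~\eqref{eq:weak}.

Fix $\eps>0$ and let $r$ be small. Outside a set of points $x$ of measure $C\eps$, the
disc $B(\ph(x),r)$ is at distance at least $5r/\eps$ from the boundary of the square, and
meets no $L_j$ with $M^{-j}>r/\eps$. Let $y,z\in B(x,r)$. In the square, travel from
$\ph(y)$ a distance $4r/\eps$ perpendicular to $\ell$, return, and go straight to
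$\ph(z)$. Translate this path by a random vector of length at most $\eps r$. It meets all
the remaining grids. With $M^{-J}\approx\eps r$, lift it so that it starts with the first
$J$ digits of $y$ and ends with those of $z$, the other digits being random and constant.
The endpoints are within $C\eps r$ of $y$ and $z$, and the expected length in $A$ is at
most $C(\eps)r\mu(A)/\mu(B(x,r))$. Hence
$\bar e^{\,\ell}_\delta(x,r)\le C\eps+C(\eps)\delta$ for all $\ell$.

So hyperplanes are asymptotically connected in the mean. As in $Y$, every small ball
contains well-separated points with the same coordinates. Therefore $X$ does not embed in
$L^1$, although $Y\times Y$ does.
\end{example}

\begin{remark}
The set $N$ cannot be omitted from Theorem~A. On the weighted line in the last example
of~\cite{EGLS}, a half-line has a non-minimal asymptotic limit at the origin. The proof
of Corollary~\ref{cor:rect} shows that this is impossible at a point outside $N$.
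\end{remark}

\begin{remark}
We leave two questions open. Theorem~C gives flatness in measure, while flatness almost
everywhere holds in the setting of Corollary~\ref{cor:rect} and in Carnot
groups~\cite{Ver}. We do not know whether connectedness of hyperplanes always gives this
stronger convergence. Also, we have proved that connectedness is sufficient for the
equivalent properties in Theorem~C, but we do not know whether some form of it is
necessary.
\end{remark}

\end{document}
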